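\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{fed}{\textbf{Definition}}[section]
\newtheorem{thm}[fed]{\textbf{Theorem}}
\newtheorem{lemma}[fed]{\textbf{Lemma}}
\newtheorem{cor}[fed]{\textbf{Corollary}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}
\title{A Hamiltonian version of Berger's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If a fiberwise starshaped hypersurface in the cotangent bundle of a closed simply connected manifold is invariant under time reversal and all its Reeb orbits are closed, then they all have the same minimal period. This proves Berger's conjecture in every dimension, for Riemannian as well as for reversible Finsler metrics.
\end{abstract}

\section{Introduction}

Two of the basic theorems on manifolds all of whose geodesics are closed \cite{besse} have turned out to be theorems about Reeb flows. One is Wadsley's theorem \cite{wadsley} that the geodesics have a common period. The other is the Bott--Samelson theorem, by which the universal cover has the cohomology ring of a compact rank one symmetric space, see \cite{frauenfelder-labrousse-schlenk}. Berger conjectured that on a simply connected manifold more is true: all geodesics have the same \emph{minimal} period.

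For $S^2$ this was proved by Gromoll and Grove \cite{gromoll-grove}. Radeschi and Wilking \cite{radeschi-wilking} proved it for Riemannian metrics on topological spheres of dimension at least four. After partial results of Olsen \cite{olsen}, the three dimensional case was settled in a recent preprint of Dittmer \cite{dittmer}. For manifolds with the cohomology of $\mathbb{C}P^m$ or $\mathbb{H}P^m$, $m\geq 2$, or of the Cayley plane, the conjecture has to our knowledge remained open.

Frauenfelder, Lange and Suhr \cite{frauenfelder-lange-suhr} showed that in dimension two time reversal is all that matters. If the characteristics of a Hamiltonian structure on $S^*S^2=\mathbb{R}P^3$ are closed and are reversed by a fixed point free real structure, then they are the orbits of a free circle action. Without the real structure this fails because of the Katok metrics \cite{ziller}.

The literal extension of their theorem to higher dimensions is false. For an integer $a\geq 2$ consider the Brieskorn manifold
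$$\{z\in S^7\subset\mathbb{C}^4: z_0^{2a}+z_1^2+z_2^2+z_3^2=0\},$$
which is diffeomorphic to $S^2\times S^3=S^*S^3$, see \cite{uebele}. Restrict the standard contact form of $S^7$ to it and divide by $|z_0|^2+a(|z_1|^2+|z_2|^2+|z_3|^2)$. The Reeb flow is then $(e^{it}z_0,e^{iat}z_1,e^{iat}z_2,e^{iat}z_3)$. Complex conjugation reverses the contact form, and it has no fixed point since all exponents are even. Nevertheless both $2\pi$ and $2\pi/a$ occur as minimal periods.

So one has to remember more about an energy hypersurface than its diffeomorphism type. We keep the following two properties of a unit cotangent bundle $\Sigma\subset T^*M$.
\begin{description}
\item[(i)] $\Sigma$ is invariant under $(q,p)\mapsto(q,-p)$.
\item[(ii)] $\Sigma$ is fiberwise starshaped.
\end{description}
Our main result, Theorem~\ref{main}, says that if $M$ is closed and simply connected and all Reeb orbits on such a hypersurface are closed, then they have the same minimal period. No convexity is needed. Berger's conjecture and its analogue for reversible Finsler metrics are special cases. Lens spaces show that simple connectivity cannot be dropped. Whether the geodesics are simple is a different question, which we do not address.

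Radeschi and Wilking use that the energy is perfect for rational $S^1$-equivariant cohomology. We work instead modulo two, with the reflection and the half turn of loops. The reflection equivariant cohomology of the free loop space splits into stages, which for a symmetric metric correspond to the iterates of the prime geodesics. We call an action level complete if its sublevel set carries exactly the first few stages. An argument of Bott--Samelson type shows that the levels just above the multiples of the common period are complete. Passing to the fixed set of the half turn shows that half of a complete level is complete. Hence complete levels are dense, and each critical level contributes whole stages. This is possible only if the critical manifold is all of $\Sigma$.

The halving step adapts the doubling argument of OpenAI's preprint \cite{openai} on the existence of infinitely many closed geodesics on spheres, which Chen, Deng and Zhang \cite{chen-deng-zhang} extended to projective spaces. From there we take the use of these two symmetries, the pairing of the classes of an odd stage by an evaluation class, and the rank count in the Gysin sequence. No result of these preprints is assumed. They obtain the stages from the symmetric metric. Since only the cohomology ring of our manifold is known, we construct the stages by an equivariant form of the Goresky--Hingston product \cite{goresky-hingston}. The energy is replaced by homogeneous generating functions in the manner of Chaperon \cite{chaperon} and Givental \cite{givental}, and our use of sheaves is modelled on \cite{guillermou-kashiwara-schapira}.

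\section{Real starshaped hypersurfaces}

Throughout, $M$ is a closed simply connected manifold of dimension $n\geq2$.

\begin{fed}
A \emph{real starshaped hypersurface} is a level set $\Sigma=h^{-1}(1)$ of a smooth function $h\colon T^*M\setminus M\to(0,\infty)$ with $h(q,cp)=|c|\,h(q,p)$ for all $c\neq0$. It is called \emph{periodic} if all orbits of the Hamiltonian flow $\phi^s$ of $h$ are closed.
\end{fed}
The flow $\phi^s$ preserves the Liouville form, commutes with positive scalings of the fibers, and restricts to the Reeb flow on $\Sigma$. The involution $\rho(q,p)=(q,-p)$ acts freely on $\Sigma$ and satisfies $\rho\phi^s=\phi^{-s}\rho$. We quote the two theorems mentioned at the beginning. For the first see \cite{wadsley} and \cite{kegel-lange}, for the second \cite{frauenfelder-labrousse-schlenk}.

\begin{thm}\label{known}
Let $\Sigma\subset T^*M$ be a periodic real starshaped hypersurface.
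\begin{description}
\item[(i)] There is a time $s>0$ with $\phi^s=\mathrm{id}$.
\item[(ii)] The integral cohomology ring of $M$ is that of a sphere, a complex or quaternionic projective space, or the Cayley plane.
\end{description}
\end{thm}
From now on $\Sigma$ is periodic, and $h$ is scaled so that the smallest time in (i) is $1$. All cohomology is \v{C}ech cohomology with coefficients in $\F=\mathbb{Z}_2$. On path spaces and their open subsets it agrees with singular cohomology. By (ii),
$$H^*(M)=\F[x]/(x^{m+1}),\qquad \deg x=d\geq2,\qquad n=dm,$$
and we put $\mu=n+d-2$.

We need three facts about the Borel cohomology of a pair $X$ with an action of $\Gamma=\mathbb{Z}_2$ or $\mathbb{Z}_2^2$. Let $v\in H^1(B\Gamma)$ be a nontrivial character with kernel $\Gamma'$. First, there is the \emph{Gysin sequence}
$$H^{i-1}_\Gamma(X)\xrightarrow{\ v\ }H^i_\Gamma(X)\xrightarrow{\ \res\ }H^i_{\Gamma'}(X)\xrightarrow{\ \tr\ }H^i_\Gamma(X)\xrightarrow{\ v\ }H^{i+1}_\Gamma(X).$$
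Second, for compact $X$ the \emph{localization theorem} says that restriction to the points whose stabilizer is not contained in $\Gamma'$ becomes an isomorphism after inverting $v$, see \cite[Section III.3]{tomdieck}. Third, if the lowest nonzero group $H^i(X)$ is one dimensional, then its generator has a unique lift to $H_\Gamma^i(X)$. We call this lift the \emph{bottom class}. By uniqueness, a cross product of bottom classes is a bottom class.

\section{The stages of the loop space}\label{stages}

Let $\Lambda=C^0(\mathbb{R}/\mathbb{Z},M)$, let $M\subset\Lambda$ be the constant loops, and let $\Omega$ be the loops based at a point $o$. By Lemma~\ref{based} in the appendix, $H^i(\Omega,o)$ is one dimensional for
$$i=N\mu-n+1\quad\text{and}\quad i=N\mu,\qquad N\geq1,$$
and zero otherwise. The Serre spectral sequence shows that the lowest nonzero group of $(\Lambda,M)$ is $H^{d-1}(\Lambda,M)\cong H^{d-1}(\Omega,o)$.

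The involutions $r\gamma(t)=\gamma(-t)$ and $\tau\gamma(t)=\gamma(t+\frac12)$ generate a group $K\cong\mathbb{Z}_2^2$. Let $R=\langle r\rangle$. We write $H^*(BK)=\F[w,v]$, where the character $w$ has kernel $\langle\tau\rangle$ and $v$ has kernel $R$. Then $H^*(BR)=\F[w]$. Set
$$A=H^*_K(\Lambda,M),\qquad B=H^*_R(\Lambda,M).$$
Evaluation at time zero makes $B$ a module over $\F[w,x]$. Running through a loop twice identifies $\Lambda$ with the fixed set $\Lambda^\tau$. Restriction to this set is therefore a map
$$A\to H_K^*(\Lambda^\tau,M)=B[v],\qquad a\mapsto a^\tau.$$

To construct classes we view loops as paths in $M\times M$. Fix an auxiliary Riemannian metric and a small $\ell>0$, and let $W=\{\mathrm{dist}<2\ell\}$ be the tubular neighborhood of the diagonal $M\subset M\times M$. On $W$ we use the coordinates $(z,y)\in TM$ given by
$$(q,q')=\big(\exp_z(-y/2),\exp_z(y/2)\big).$$
The swap $\sigma$ of the two factors acts by $y\mapsto-y$. Let $P$ be the space of paths $c\colon[0,1]\to M\times M$ with both ends in $W$, and $P_0$ the open subset of paths inside $W$. The group $K$ acts by $rc=\sigma c$ and $\tau c(t)=\sigma c(1-t)$. The formula $c(t)=(\gamma(t/2),\gamma(-t/2))$ embeds $\Lambda$ equivariantly as the paths with ends on the diagonal. The inclusions $(\Lambda,M)\subset(P,P_0)$ and $(\Lambda^\tau,M)\subset(P^\tau,P_0^\tau)$ are homotopy equivalences on both members, so we identify their equivariant cohomologies.

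Let $\Delta_N=\{0=t_0\leq t_1\leq\dots\leq t_N=1\}$, where $r$ acts trivially and $\tau$ by $t_i\mapsto1-t_{N-i}$. For $(c,t)\in P\times\Delta_N$ let $c_i$ be the piece $c|_{[t_{i-1},t_i]}$, reparametrized on $[0,1]$. Define
\begin{align*}
\mathcal{U}_N&=\{(c,t): c(t_i)\in W\text{ for all }i\},\\
Z_N&=\{(c,t): c(t_i)\in M\text{ for }0<i<N,\text{ and no }c_i\text{ stays inside }W\}.
\end{align*}
The set $Z_N$ is closed, lies in the open set $\mathcal{U}_N$, and misses $P_0\times\Delta_N$ and $P\times\partial\Delta_N$. For every subgroup $\Gamma\subset K$, excision and the Thom isomorphism of the simplex give an integration map
$$I_N\colon H_\Gamma^*(\mathcal{U}_N,\mathcal{U}_N\setminus Z_N)\to H_\Gamma^*\big((P,P_0)\times(\Delta_N,\partial\Delta_N)\big)\cong H_\Gamma^{*-N+1}(P,P_0).$$
Recording the pieces and the inner cut points defines the \emph{cut map}
$$(\mathcal{U}_N,\mathcal{U}_N\setminus Z_N)\to Q_N:=(P,P_0)^N\times(W,W\setminus M)^{N-1}.$$
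It is equivariant if $r$ and $\tau$ act on $P$ as above and on $W$ by $\sigma$, and $\tau$ in addition reverses the order of the factors of each kind. Let $\omega_N$ be the pullback of the bottom class of $Q_N$, and put
$$U_N=I_N(\omega_N)\in A^{N\mu-n+1}.$$
We use the same symbols after restricting the group. Thus $U_1$ is the bottom class of $(P,P_0)$. For the group $R$, the class $\omega_N$ is the product of the classes $U_1(c_i)$ and $\Theta(c(t_i))$, where $\Theta$ is the Thom class of the diagonal. We write $x_i$ for the pullback of $x$ to $\mathcal{U}_N$ under $z(c(t_i))$, so that $x_0=x$.

\begin{lemma}\label{basis}
Let $B_N=\F[w,x]\,U_N\subset B$.
\begin{description}
\item[(i)] The classes $w^aU_N$ with $N\geq 1$ and $0\leq a<n$ restrict to a basis of $H_R^*(\Omega,o)$.
\item[(ii)] $B=\bigoplus_{N\geq1}B_N$, and $B_N$ has the basis $w^ax^iU_N$ with $0\leq a<n$, $0\leq i\leq m$.
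\item[(iii)] There is $\epsilon\in\F$ such that $x_i\omega_N=(x+i\epsilon w^d)\omega_N$ in $R$-equivariant cohomology for all $i$ and $N$.
\end{description}
\end{lemma}
\textbf{Proof: }The restriction of $\Theta$ to the diagonal is $e=\sum_i w_i(TM)w^{n-i}$, a polynomial in $w$ and $x$ which is monic of degree $n$ in $w$. On $P\times[0,1]$ consider the class $\Theta(c(t))\,U_1(c|_{[t,1]})$. It is supported on the closed set where $c(t)\in M$ and $c|_{[t,1]}$ leaves $W$. Hence it defines an element of $H_R^*((P,P_0)\times[0,1])$ which vanishes at $t=1$. At $t=0$ it equals $eU_1$. Therefore $eU_1=0$. Applying this to the first piece gives $eU_N=0$. In particular $w^nU_N=0$ on $\Omega$.

By Lemma~\ref{nonzero} in the appendix, $U_N$ restricts to the generator of the ordinary group $H^{N\mu-n+1}(\Omega,o)$. In the Gysin sequence of $(\Omega,o)$ for $R$ the transfer thus vanishes outside the degrees $N\mu$, so multiplication by $w$ is injective outside these degrees. It follows that $w^{n-1}U_N\neq0$. This class is killed by $w$, so the transfer is injective in degree $N\mu$. Hence the $U_N$ span $H_R^*(\Omega,o)$ modulo $w$, and they generate it over $\F[w]$. The classes in (i) have distinct degrees, which proves (i). Now (ii) follows from the Leray--Hirsch theorem for evaluation at time zero and from $eU_N=0$.

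The evaluations of a loop at $0$ and $\frac12$ are homotopic. So $(x_0+x_1)U_1$ vanishes in ordinary cohomology and lies in $wB^{2d-2}$. By (ii) it equals $\epsilon w^dU_1$ for some $\epsilon$. Applying this to the pieces $c_1,\dots,c_i$ gives (iii). \hfill $\square$
\\ \\
We call $B_N$ the $N$-th \emph{stage} and write $B_{\leq j}=B_1\oplus\dots\oplus B_j$. Even and odd stages behave differently under the half turn.

\begin{lemma}\label{lifts}
There are $\F[w,v]$-submodules $A_N\subset A$ with the following properties.
\begin{description}
\item[(i)] For even $N$ we have $B_N=\res A_N$ and $A_N^\tau\subset B_{N/2}[v]$.
\item[(ii)] For odd $N$ we have $B_N=\res A_N+x\,\res A_N$ and $A_N^\tau=0$.
\end{description}
\end{lemma}
\textbf{Proof: }For $N=2k$ the map $z(c(t_k))$ is $K$-invariant, so $x_k$ is a $K$-equivariant class. Let $A_N$ be generated by the classes $I_N(x_k^i\omega_N)$, $i\geq0$. They restrict to $(x+k\epsilon w^d)^iU_N$, whence $\res A_N=B_N$.

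For odd $N$ use the map $P\to M\times M$ given by $z$ at the two ends. It is equivariant if $K/R$ swaps the factors. Steenrod's external square of $x$ pulls back to a class $\pi\in H_K^{2d}(P)$ with $\res\,\pi=x_0x_N$. Let $A_N$ be generated by the classes $\pi^iU_N$, $i\geq0$. They restrict to $(x^2+\epsilon w^dx)^iU_N$, whence $B_N=\res A_N+x\,\res A_N$.

It remains to restrict to $\Lambda^\tau$. The Thom class of $\Delta_N$ restricts to $v^b$ times that of $\Delta_N^\tau$, where $b$ is the codimension. Hence $v^bI_N(\alpha)^\tau$ is obtained by restricting $\alpha$ to $\Lambda^\tau\times\Delta_N^\tau$ and integrating over $\Delta_N^\tau$. The factor $v^b$ affects neither assertion.

Let $N$ be odd. The class $U_1^\tau$ lies in $B^{d-1}\cong H^{d-1}(\Omega,o)$. It vanishes, since the squaring map of $\Omega$ acts on this group as multiplication by two. The middle copy of $(P,P_0)$ is a $K$-invariant factor of $Q_N$, so $U_1$ of the middle piece is a factor of $\omega_N$. On $\Lambda^\tau\times\Delta_N^\tau$ the middle piece lies in $P^\tau$. Therefore $U_N^\tau=0$.

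Let $N=2k$ and identify $\Lambda^\tau\times\Delta_N^\tau$ with $\Lambda\times\Delta_k$. On this set $\mathcal{U}_N$ and $Z_N$ become $\mathcal{U}_k$ and $Z_k$. The cut map becomes the cut map to $Q_k$, followed by the map $Q_k\to Q_{2k}$ which sends $(c_1,\dots,c_k;e_1,\dots,e_{k-1})$ to
$$\big(c_1,\dots,c_k,\tau c_k,\dots,\tau c_1;\ e_1,\dots,e_{k-1},z(c_k(1)),\sigma e_{k-1},\dots,\sigma e_1\big).$$
The latter is equivariant if $\tau$ acts trivially on $Q_k$. The bottom class of $Q_{2k}$ is the product of the bottom classes of its $K$-invariant factors, which are of three kinds. A pair of opposite copies of $(P,P_0)$ contributes an element of degree $2d-2$ of $B[v]$. By Lemma~\ref{basis}(ii) this lies in $\F[w,v]U_1$. A pair of opposite copies of $(W,W\setminus M)$ contributes an element of $\F[w,v,x]\Theta$, by the Thom isomorphism. The middle copy of $(W,W\setminus M)$ contributes a polynomial in $w,v,x_k$. So $x_k^i\omega_{2k}$ restricts to $f\omega_k$, where $f$ is a polynomial in $w,v,x_0,\dots,x_k$. By Lemma~\ref{basis}(iii), $I_k(f\omega_k)\in B_k[v]$. \hfill $\square$

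\section{Generating functions}

\begin{lemma}\label{short}
There are $\delta_0>0$ and a smooth family of functions $G_\delta$ on $T^*M\setminus M$, $|\delta|<\delta_0$, even and positively homogeneous of degree one, such that $G_0=0$, $\partial_\delta G_\delta>0$, and
$$g_\delta(q,q',\xi)=\langle\xi,y\rangle-G_\delta(z,\xi),\qquad (q,q')\in W,\quad \xi\in T_z^*M\setminus\{0\},$$
generates $\phi^\delta$. This means that $((q,-\partial_qg_\delta),(q',\partial_{q'}g_\delta))$ maps the set $\{\partial_\xi g_\delta=0\}$ diffeomorphically onto the graph of $\phi^\delta$.
\end{lemma}
\textbf{Proof: }For small $\delta$ consider
$$\Gamma_\delta=\{(q,q';-p,p'):\phi^\delta(q,p)=(q',p')\}\subset T^*W.$$
Write covectors locally as $\zeta\,dz+\xi\,dy$. The projection $\Gamma_\delta\to T^*M\setminus M$ to $(z,\xi)$ is globally defined and homogeneous. It is a diffeomorphism for $\delta=0$, hence for small $\delta$. Using it, define $G_\delta=\langle\xi,y\rangle$. The Liouville form vanishes on $\Gamma_\delta$, so $dG_\delta=y\,d\xi-\zeta\,dz$. This says that $g_\delta$ generates $\phi^\delta$. Since $\rho\phi^\delta=\phi^{-\delta}\rho$, the set $\Gamma_\delta$ is invariant under the cotangent lift of $\sigma$. Hence $G_\delta$ is even. At $\delta=0$ we have $y=0$ and $\partial_\delta G_\delta=\langle\xi,\partial_ph\rangle=h>0$. \hfill $\square$
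\\ \\
A \emph{polygon} with $\nu$ edges is a sequence $(q_0,\dots,q_\nu)$ with $(q_{i-1},q_i)\in W$. Let $(z_i,y_i)$ be the coordinates of the $i$-th edge. Over the manifold of polygons consider the vector bundle $\bigoplus_iT^*_{z_i}M$ with the norm $\|\xi\|^2=\frac1\nu\sum_i|\xi_i|^2$. Choose a smooth function $\chi\colon[0,\infty)\to[0,1]$ which vanishes near $0$, equals $1$ on $[5^{-\nu},\infty)$, and satisfies $|t\chi'(t)|\leq1$. When $\nu$ is later decreased we keep the same $\chi$. For $|s|<\nu\delta_0$ define
$$F_s=\sum_{i=1}^\nu\Big(\langle\xi_i,y_i\rangle-\chi\big(|\xi_i|/\|\xi\|\big)\,G_{s/\nu}(z_i,\xi_i)\Big).$$
Off the zero section this function is smooth, is homogeneous in $\xi$, and satisfies $\partial_sF_s<0$.

\begin{lemma}\label{critical}
If $\ell$ and then $\delta_0$ are chosen small enough, the following holds for all $\nu$.
\begin{description}
\item[(i)] Where $|y_i|\geq\ell/2$, the derivative of $F_s$ with respect to $\xi_i$ in the direction dual to $y_i$ is bounded below by a positive constant.
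\item[(ii)] The points at which the derivatives of $F_s$ with respect to $\xi$ and $q_1,\dots,q_{\nu-1}$ vanish correspond bijectively to the orbit segments $(q_i,p_i)=\phi^{is/\nu}(q_0,p_0)$. Near these points all cutoff factors equal $1$. At them $\partial_{q_0}F_s=-p_0$ and $\partial_{q_\nu}F_s=p_\nu$.
\end{description}
\end{lemma}
\textbf{Proof: }There is a constant $C$ with $|G_\delta|\leq C|\delta||\xi|$ and $|\partial_\xi G_\delta|\leq C|\delta|$. By the properties of $\chi$, the derivative of the terms containing $G$ with respect to $\xi_i$ has norm at most $C\delta_0(2+\nu5^{-\nu})\leq3C\delta_0$. This gives (i) once $3C\delta_0<\ell/2$.

When differentiating with respect to a vertex, we move the $\xi_i$ by parallel transport, so that the cutoff factors stay constant. For small $\ell$ and $\delta_0$, the derivative of the $i$-th summand with respect to either of its vertices has norm between $|\xi_i|/2$ and $2|\xi_i|$. Indeed, for $y_i=0$ and $s=0$ it equals $\pm\xi_i$. If the derivatives at the inner vertices vanish, then consecutive $|\xi_i|$ differ by a factor of at most $4$, so $|\xi_i|>5^{-\nu}\|\xi\|$ for all $i$. The same holds for the sum without cutoff. Now (ii) follows from Lemma~\ref{short}. \hfill $\square$
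\\ \\
Let $\Pi$ be the manifold of polygons satisfying one of four boundary conditions:
$$\text{(a) none},\qquad\text{(b) }q_0=o,\qquad\text{(c) }q_0=o,\ q_\nu=q,\qquad\text{(d) }q_0=q_\nu.$$
Let $D$ and $S$ be the unit disk and sphere bundle over the compact subset of $\Pi$ where all $|y_i|\leq\ell$. Let $D_c$ be the part of $D$ over the constant polygons. For $0\leq s<\nu\delta_0$ put
$$Y_s=S\cap\{F_s\leq0\},\qquad X_s=(D,\,Y_s\cup D_c).$$
The sets $Y_s$ increase with $s$ and contain $S\cap D_c$. The compact pair $X_s$ is our substitute for the paths of length at most $s$ modulo the constant ones.

The equation $F_T=0$ defines a smooth function $T$ on an open part of the sphere bundle, and $Y_{s'}\setminus Y_s=\{s<T\leq s'\}$. By Euler's identity, the critical points of $T$ with value $s$ are the critical points of $F_s$ of norm one. By Lemma~\ref{critical}(ii) there are none in the cases (a) and (b). In case (c) they correspond to the points of the fiber $\Sigma_o$ which $\phi^s$ maps to $\Sigma_q$. In case (d) they correspond to the fixed points of $\phi^s$ on $\Sigma$. Linearizing the same equations identifies the kernel of the Hessian of $T$ with $T\Sigma_o\cap d\phi^{-s}(T\Sigma_q)$ in case (c), and with $\ker(d\phi^s-\mathrm{id})\subset T\Sigma$ in case (d).

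By Lemma~\ref{critical}(i), $T$ has a gradient-like vector field which is tangent to the fibers of $S$ wherever some $|y_i|\geq3\ell/4$. Its flow does not leave $S$, so Morse theory applies to $T$ as on a closed manifold. Together with the continuity of \v{C}ech cohomology this gives
\begin{equation}\label{morse}
H^*(Y_{s'},Y_s)=0\quad\text{if $T$ has no critical value in $(s,s']$.}
\end{equation}

\begin{lemma}\label{acyclic}
In the cases (a) and (b) we have $H^*(X_s)=0$.
\end{lemma}
\textbf{Proof: }By (\ref{morse}) and excision we may assume $s=0$. Over a constant polygon the two members of the pair $X_0$ agree. Over any other polygon they are a disk and a hemisphere. The claim follows from the Vietoris--Begle theorem. \hfill $\square$
\\ \\
In the cases (b) and (d) let $f\colon D\to M$ be given by $q_\nu$, and set
$$\mathcal{L}_s=Rf_*\F_{D\setminus Y_s}[n\nu],$$
where the constant sheaf on $D\setminus Y_s$ is extended by zero. Its stalk at $q$ computes the cohomology of the part of $(D,Y_s)$ over $q$, with degrees lowered by $n\nu$.

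\begin{lemma}\label{constant}
The cohomology sheaves of $\mathcal{L}_s$ are locally constant on every open subset of $M$ over which $s$ is a regular value of $T$ on each fiber of $f$.
\end{lemma}
\textbf{Proof: }Extend $(D,Y_s)$ over all of $\Pi$ and push the sheaf forward to $\Pi$ first. Where some $|y_i|\geq\ell/2$, Lemma~\ref{critical}(i) shows that the fiber of $\{F_s\leq0\}$ is the region below the graph of a continuous homogeneous function. So the fiber of $Y_s$ is a disk and the stalk vanishes. Thus the direct image on $\Pi$ has compact support, and the extension did not change it. It lies in an exact triangle with the constant sheaf and the direct image of $\F_{Y_s}$ from the sphere bundle.

Over the given open set, the microsupport of $\F_{Y_s}$ consists of zero covectors and multiples of $dF_s$ at zeros of $F_s$. Apply the estimate for proper direct images \cite[Proposition 5.4.4]{kashiwara-schapira} twice. A nonzero covector in the microsupport of $\mathcal{L}_s$ must then pull back under $f$ to such a multiple of $dF_s$. This would give a critical point of $T$ on a fiber. So the microsupport lies in the zero section, which by \cite[Proposition 5.4.5]{kashiwara-schapira} implies the claim. \hfill $\square$
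\\ \\
In case (d) we write $X_s^\nu$ and take indices modulo $\nu$. For even $\nu$ the group $K$ acts by
$$r\colon(q_i,\xi_i)\mapsto(q_{-i},-\xi_{1-i}),\qquad\tau\colon(q_i,\xi_i)\mapsto(q_{i+\nu/2},\xi_{i+\nu/2}).$$
It preserves $F_s$ because $G_\delta$ is even, and $r$ acts on the critical points as $\rho$. Joining the vertices by short geodesics maps closed polygons equivariantly to $\Lambda$. For $\Gamma\subset K$, pulling back and multiplying by the Thom class of $(D,S)$ defines
$$\Phi\colon H_\Gamma^*(\Lambda,M)\to H_\Gamma^*(X_s^\nu).$$
We lower the degrees on the right by $n\nu$, so that $\Phi$ preserves them. The map $\Phi$ is linear over $H_\Gamma^*(\Lambda)$. It commutes with the Gysin sequences and with the restriction from $s'$ to $s<s'$.

\begin{lemma}\label{fixed}
Let $\nu$ be divisible by four. Then $(X_s^\nu)^\tau=X_{s/2}^{\nu/2}$, and the restriction map
$$H_K^*(X_s^\nu)\to H_R^*(X_{s/2}^{\nu/2})[v]$$
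becomes an isomorphism after inverting $v$. It sends $\Phi(a)$ to $e'\,\Phi(a^\tau)$, where the class $e'$ does not depend on $a\in A$.
\end{lemma}
\textbf{Proof: }The first assertion is immediate from the definitions. In the same way, the fixed pairs of $r\tau$ and of $K$ are pairs of type (a) with $\nu/2$ and $\nu/4$ edges. They are acyclic by Lemma~\ref{acyclic}. So the union of the fixed pairs of $\tau$ and $r\tau$ has the cohomology of the fixed pair of $\tau$, and the localization theorem gives the second assertion. In the third, $e'$ is the Euler class of the subbundle on which $\tau$ acts as $-1$. \hfill $\square$

\section{Complete levels}

\begin{fed}
The pair $X_s^\nu$ is called \emph{complete} if for some $j\geq0$ the map
$$\Phi\colon B_{\leq j}\to H_R^*(X_s^\nu)$$
is an isomorphism.
\end{fed}
The Reeb vector field is nowhere tangent to a fiber of $\Sigma\to M$. We can therefore fix $\varepsilon\in(0,1)$ such that no orbit returns to its initial fiber at a time in $(0,\varepsilon]$.

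\begin{thm}\label{period}
If $N$ is a positive integer, $\nu$ is even, and $N+1<\nu\delta_0$, then $X^\nu_{N+\varepsilon}$ is complete.
\end{thm}
\textbf{Proof: }\emph{Step 1. In case (c), with $q\neq o$ close to $o$, the total dimension of $H^*(Y_{N+\varepsilon},Y_N)$ is one.}

For $q=o$ the only critical value of $T$ in $[N-\varepsilon,N+\varepsilon]$ is $N$. Since $\phi^N=\mathrm{id}$, the critical set is a nondegenerate critical manifold $\Sigma_o\cong S^{n-1}$. By the Morse--Bott lemma with parameter $q$, near this sphere we have
$$T=t(q,\theta)+|\eta_+|^2-|\eta_-|^2,\qquad\theta\in\Sigma_o,\qquad t(o,\theta)=N,$$
with normal coordinates $\eta_\pm$. For $q$ close to $o$, the group in question is therefore a degree shift of $H^*(\Sigma_o,\{t(q,\cdot)\leq N\})$. By Lemma~\ref{critical}(ii), $\partial_qt(o,\theta)=b(\theta)\theta$ for a positive function $b$. In a chart,
$$t(q,\theta)-N=b(\theta)\langle\theta,q-o\rangle+O(|q-o|^2)$$
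in the $C^1$-norm on $\Sigma_o$. Hence $\{t(q,\cdot)\leq N\}$ is isotopic to a hemisphere, which proves the claim.

\emph{Step 2. Let $X^o$ be the part of $X^\nu_{N+\varepsilon}$ over $o$. There is an integer $\kappa$ such that $\Phi\colon H^i(\Omega,o)\to H^i(X^o)$ is bijective for $i\leq\kappa$, and $H^i(X^o)=0$ for $i>\kappa$.}

We use the complexes $\mathcal{L}_s$ of case (b). Let $\mathcal{E}$ be the derived direct image of the constant sheaf under the end point map of the space of paths starting at $o$. Its cohomology sheaves are locally constant with stalk $H^*(\Omega)$. The Thom class defines morphisms $\mathcal{E}\to\mathcal{L}_s$, which we complete to exact triangles $\mathcal{C}_s\to\mathcal{E}\to\mathcal{L}_s$.

Let $C_+$ and $L_+$ be the stalks of $\mathcal{C}_N$ and $\mathcal{L}_N$ at $o$. By (\ref{morse}) they are also the stalks of $\mathcal{C}_{N+\varepsilon}$ and $\mathcal{L}_{N+\varepsilon}$ at $o$, and by Lemma~\ref{constant} at every nearby point $q$. Let $C_0$ and $L_0$ be the stalks of $\mathcal{C}_N$ and $\mathcal{L}_N$ at such a point $q\neq o$. Step 1 and the octahedral axiom give exact triangles
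$$Q\to L_+\to L_0,\qquad C_+\to C_0\to Q,$$
where $H^*(Q)$ is one dimensional, say of degree $\kappa$. The composition $C_0\to Q\to L_+$ factors through the stalk of $\mathcal{E}$.

Since $\phi^N=\mathrm{id}$, Lemma~\ref{constant} shows that $\mathcal{L}_N$ and $\mathcal{C}_N$ have constant cohomology sheaves on the simply connected manifold $M'=M\setminus\{o\}$. By Lemma~\ref{acyclic}, restriction to the constant polygon identifies $H^*(M;\mathcal{L}_N)$ with $\F$, generated by the Thom class. So this group injects into $H^*(L_+)$. Since the path space is contractible, it also follows that $H^*(M;\mathcal{C}_N)=0$. The exact sequences of $(M,o)$ now give
\begin{equation}\label{puncture}
H^i(C_+)\cong H_c^{i+1}(M';\mathcal{C}_N),\qquad H^i(L_+)\twoheadrightarrow H_c^{i+1}(M';\mathcal{L}_N).
\end{equation}
The groups on the right are computed by spectral sequences starting with $H_c^*(M')\otimes H^*(C_0)$ and $H_c^*(M')\otimes H^*(L_0)$. The lowest and highest degrees of $H_c^*(M')$ are $d$ and $n$, and the lowest and highest corner terms survive.

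We have $H^*(C_0)\neq0$, because $H^*(L_0)$ is bounded and $H^*(\Omega)$ is not. Let $i_0$ be its lowest degree. By (\ref{puncture}) the lowest degree of $H^*(C_+)$ is $i_0+d-1>i_0$. So $H^{i_0}(C_0)$ injects into $H^{i_0}(Q)$. Hence $i_0=\kappa$, this injection is bijective, and $H^i(C_+)=0$ for $i\leq\kappa$. Thus $H^i(\Omega)\to H^i(L_+)$ is bijective for $i<\kappa$ and injective for $i=\kappa$.

If $H^*(L_0)\neq0$, let $i_1$ be its highest degree. By (\ref{puncture}) we have $H^{i_1+n-1}(L_+)\neq0$. This group comes from $Q$, so $i_1+n-1=\kappa$. In any case $H^i(L_0)=0$ for $i\geq\kappa$. It follows that $H^i(L_+)=0$ for $i>\kappa$, and that $H^\kappa(C_0)\cong H^\kappa(Q)$ maps onto $H^\kappa(L_+)$. Hence so does $H^\kappa(\Omega)$. Splitting off the summand $\F$ of the constant loop on both sides proves the claim.

\emph{Step 3. The same statement holds $R$-equivariantly.}

Induction on $i$ in the Gysin sequences shows that $\Phi\colon H_R^i(\Omega,o)\to H_R^i(X^o)$ is bijective for $i\leq\kappa$. Here one proves injectivity in degree $i$ first and uses it for surjectivity. The fixed pair of $r$ in $X^o$ is of type (b), hence acyclic. By localization, every class in $H_R^*(X^o)$ is killed by a power of $w$. In degrees above $\kappa$ multiplication by $w$ is injective, so $H_R^i(X^o)=0$ for $i>\kappa$.

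\emph{Step 4. Conclusion.}

By Step 3 the transfer maps onto $H_R^\kappa(X^o)$. It therefore maps onto $H_R^\kappa(\Omega,o)$ as well, and $w$ kills this group. By Lemma~\ref{basis}(i), $\kappa$ lies in none of the intervals $[k\mu-n+1,k\mu)$. So for some $j\geq0$ the classes $\Phi(w^aU_k)$ with $0\leq a<n$ and $1\leq k\leq j$ restrict to a basis of $H_R^*(X^o)$.

By the choice of $\varepsilon$ and Lemma~\ref{constant} in case (d), the cohomology of the fibers of $X^\nu_{N+\varepsilon}\to M$ is locally constant. The same then holds for their $R$-equivariant cohomology. The Leray spectral sequence degenerates, and the above classes form a basis of $H_R^*(X^\nu_{N+\varepsilon})$ over $H^*(M)$. By Lemma~\ref{basis}(ii) this is the assertion. \hfill $\square$

\begin{thm}\label{half}
If $\nu$ is divisible by four and $X_s^\nu$ is complete, then $X_{s/2}^{\nu/2}$ is complete.
\end{thm}
\textbf{Proof: }Identify $H_R^*(X_s^\nu)$ with $B_{\leq j}=B_{\mathrm{ev}}\oplus B_{\mathrm{odd}}$, the sum of its even and its odd stages. Put $\mathcal{A}=H_K^*(X_s^\nu)$. Let $\mathcal{A}_{\mathrm{ev}}$ and $\mathcal{A}_{\mathrm{odd}}$ be the sums of the submodules $\Phi(A_N)$ over the even and the odd $N\leq j$, and let $O=\res\,\mathcal{A}_{\mathrm{odd}}$. By Lemma~\ref{lifts},
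$$B_{\mathrm{ev}}=\res\,\mathcal{A}_{\mathrm{ev}},\qquad B_{\mathrm{odd}}=O+xO.$$
The Gysin sequence reads
$$0\to\mathcal{A}/v\mathcal{A}\xrightarrow{\ \res\ }B_{\leq j}\xrightarrow{\ \tr\ }\ker v\to0.$$
In particular $\mathcal{A}$ is a finitely generated graded $\F[v]$-module. Let $\mathcal{T}$ be its torsion submodule and $t=\dim\mathcal{T}/v\mathcal{T}=\dim\ker v$. Then
\begin{equation}\label{rank}
\dim B_{\leq j}=\mathrm{rank}\,\mathcal{A}+2t.
\end{equation}
By Lemma~\ref{lifts}(ii) and Lemma~\ref{fixed} we have $\mathcal{A}_{\mathrm{odd}}\subset\mathcal{T}$.

The transfer kills $B_{\mathrm{ev}}$ and $O$, so $\ker v=\tr(B_{\mathrm{odd}})=\tr(xO)$. This has two consequences. First, $t\leq\dim B_{\mathrm{odd}}-\dim O$ and $t\leq\dim O$. Hence $2t\leq\dim B_{\mathrm{odd}}$. Put $k=\lfloor j/2\rfloor$. All stages have the same dimension, so (\ref{rank}) gives
\begin{equation}\label{lower}
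\mathrm{rank}\,\mathcal{A}\geq\dim B_{\mathrm{ev}}=\dim B_{\leq k}.
\end{equation}
Second, the map
$$\psi\colon\mathcal{T}/v\mathcal{T}\to\ker v,\qquad[a]\mapsto\tr(x\,\res\,a),$$
is onto. Both spaces have dimension $t$, so $\psi$ is injective.

Now let $a\in\mathcal{A}$. Write $\res\,a=\res\,a'+x\,\res\,a''$ with $a'\in\mathcal{A}_{\mathrm{ev}}+\mathcal{A}_{\mathrm{odd}}$ and $a''\in\mathcal{A}_{\mathrm{odd}}$. Applying the transfer gives $\psi[a'']=0$. So $a''\in v\mathcal{T}$, and therefore $\res\,a''=0$ and $a-a'\in v\mathcal{A}$. Induction on the degree yields
$$\mathcal{A}=\mathcal{A}_{\mathrm{ev}}+\mathcal{A}_{\mathrm{odd}}.$$
By Lemma~\ref{lifts} and Lemma~\ref{fixed}, the restriction of $\mathcal{A}$ to $X_{s/2}^{\nu/2}$ is thus contained in $e'\,\Phi(B_{\leq k})[v]$, where $\Phi$ now refers to $X_{s/2}^{\nu/2}$. Consequently
$$\dim H_R^*(X_{s/2}^{\nu/2})=\mathrm{rank}\,\mathcal{A}\leq\dim\Phi(B_{\leq k})\leq\dim B_{\leq k}.$$
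By (\ref{lower}) equality holds throughout. So $\Phi$ maps $B_{\leq k}$ isomorphically onto $H_R^*(X_{s/2}^{\nu/2})$. \hfill $\square$

\section{The main result and proof}

\begin{thm}\label{main}
Let $M$ be a closed simply connected manifold of dimension at least two and $\Sigma\subset T^*M$ a periodic real starshaped hypersurface. Then all Reeb orbits on $\Sigma$ have the same minimal period. In other words, they are the orbits of a free circle action.
\end{thm}

\begin{cor}\label{berger}
If all geodesics of a Riemannian or reversible Finsler metric on a closed simply connected manifold are closed, then all prime geodesics have the same length.
\end{cor}
The corollary is the case in which $h$ is the dual norm of the metric.
\\ \\
\textbf{Proof of Theorem~\ref{main}: }Recall that $1$ is the least common period. Suppose that some orbit has a period $s_0\in(0,1)$. Every minimal period is the reciprocal of an integer and exceeds $\varepsilon$, so the periods form a discrete set of rational numbers. Choose positive integers $k,N,N'$ such that
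$$s=2^{-k}(N+\varepsilon)<s_0<2^{-k}(N'+\varepsilon)=s'$$
and $s_0$ is the only period in $[s,s']$. Choose an even $\nu$ with $N'+1<2^k\nu\delta_0$, and a cutoff function $\chi$ suitable for $2^k\nu$ edges. Apply Theorem~\ref{period} with $2^k\nu$ edges, and then Theorem~\ref{half} $k$ times. We find that $X_s^\nu$ and $X_{s'}^\nu$ are complete, say with $j$ and $j'$ stages.

The restriction $H_R^*(X_{s'}^\nu)\to H_R^*(X_s^\nu)$ commutes with $\Phi$. So it is onto, we have $j\leq j'$, and its kernel is a complement of the submodule $B_{\leq j}$ in $B_{\leq j'}$. The exact sequence of the triple and excision give an isomorphism of $\F[w,x]$-modules
\begin{equation}\label{window}
H_R^*(Y_{s'},Y_s)\cong B_{\leq j'}/B_{\leq j},
\end{equation}
up to a shift in degree.

Since $\phi^{s_0}$ has finite order, its fixed set $Z\subset\Sigma$ is a nonempty closed submanifold with tangent spaces $\ker(d\phi^{s_0}-\mathrm{id})$. Hence the critical set of $T$ between the levels $s$ and $s'$ is a nondegenerate critical manifold diffeomorphic to $Z$. The group $R$ acts on it freely through $\rho$. By Morse--Bott theory and the Thom isomorphism, the left side of (\ref{window}) is isomorphic as a module to $H^*(Z/\rho)$, with a degree shift on each component.

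In particular it is nonzero, so $j<j'$. By Lemma~\ref{basis}(ii) the class $w^{n-1}x^m$, which has degree $2n-1$, then acts nontrivially on the right side of (\ref{window}). Therefore $H^{2n-1}(Z/\rho)\neq0$. As $\Sigma$ is connected and has dimension $2n-1$, this forces $Z=\Sigma$. So $\phi^{s_0}=\mathrm{id}$, contradicting $0<s_0<1$. \hfill $\square$

\appendix

\section{The based loop space}

We prove the two facts about $\Omega$ used in Section~\ref{stages}. They depend only on $M$ being a closed simply connected manifold with $H^*(M)=\F[x]/(x^{m+1})$. All cohomology in this appendix is nonequivariant. Let $u\in H^{d-1}(\Omega)$ be the cohomology suspension of $x$.

\begin{lemma}\label{based}
$H^*(\Omega)$ has a basis $\gamma_N,\,u\gamma_N$, $N\geq0$, with $\deg\gamma_N=N\mu$. Moreover $u^2=0$.
\end{lemma}
\textbf{Proof: }The Eilenberg--Moore spectral sequence of the path fibration \cite[Chapter 7]{mccleary} is multiplicative and starts with $\mathrm{Tor}^{H^*(M)}(\F,\F)$. This is the tensor product of an exterior algebra on $u$, of homological degree one, and a divided power algebra on a class of homological degree two and total degree $d(m+1)-2=\mu$. The total degree increases strictly with the homological degree. A differential raises the former and lowers the latter, so all differentials vanish. Finally, $u^2=Sq^{d-1}u$ is the suspension of $Sq^{d-1}x\in H^{2d-1}(M)=0$. \hfill $\square$

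\begin{lemma}\label{nonzero}
For every $N\geq1$ the restriction of $U_N$ to $H^*(\Omega,o)$ is nonzero.
\end{lemma}
\textbf{Proof: }Let $V$ be the open ball of radius $2\ell$ around $o$, and let $P_V\simeq\Omega$ be the space of paths in $M$ with both ends in $V$. The paths inside $V$ form a contractible subspace. Embed $P_V$ into $P$ by $c\mapsto(c,o)$. On $\Omega$ this map is homotopic to the inclusion $\Omega\subset\Lambda\subset P$. Since $M\times\{o\}$ is transverse to the diagonal, $\Theta$ restricts to the generator $\theta$ of $H^n(V,V\setminus\{o\})$. So $U_N$ restricts to
$$u_N=\int_{\Delta_N}\ \prod_{i=1}^Nu(c_i)\prod_{i=1}^{N-1}\theta(c(t_i))\in H^*(P_V),$$
where each factor $u$ is taken relative to the paths inside $V$. We have $u_1=u\neq0$. Assume that $u_N\neq0$.

Let $E$ be the space of paths in $M$ ending at $o$, and $E'\subset E$ the set of those which do not start at $o$. On $E\times\Delta_{N+1}$ consider
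$$\eta=\prod_{i=1}^N\theta(c(t_i))\,u(c_{i+1}).$$
This class is supported on the closed set where $c(t_i)=o$ and $c_{i+1}$ leaves $V$ for all $1\leq i\leq N$. That set meets $E\times\partial\Delta_{N+1}$ only in the interior of the face $t_1=0$, and there only outside $E'$. Represent $\eta$ by a cocycle which vanishes on the complement of this set, and take the slant product with $\Delta_{N+1}$. The resulting cochain on $E$ defines a class $z\in H^{N\mu}(E')$. Its coboundary is the slant product with the face $t_1=0$. Hence the connecting homomorphism sends $z$ to
$$\theta(c(0))\,u_N\in H^{N\mu+1}(E,E').$$
The path fibration is trivial up to fiber homotopy over $V$, so this class is nonzero by excision and the K\"unneth formula. Thus $z\neq0$.

The fibration $E'\to M\setminus\{o\}$ has fiber $\Omega$. Its base has cohomology only in the degrees $di$ with $0\leq i<m$. For $0<i<m$ we have $N\mu-n+1<N\mu-di<N\mu$, so $H^{N\mu-di}(\Omega)=0$. By the Serre spectral sequence, $z$ restricts to $\gamma_N$ on the fiber over a point of $V\setminus\{o\}$.

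This fiber lies in $P_V$. The suspension class is additive under concatenation, so $u(c)=\sum_iu(c_i)$ wherever all $c(t_i)$ lie in $V$. Since $u^2=0$, we get $u(c)\eta=u(c_1)\eta$. Integrating over $\Delta_{N+1}$ shows that $u_{N+1}$ restricts to $u\gamma_N$ on the fiber, and this is nonzero by Lemma~\ref{based}. \hfill $\square$

\begin{thebibliography}{99}
\bibitem{besse} A.~Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.
\bibitem{chaperon} M.~Chaperon, \emph{Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les syst\`emes hamiltoniens}, C. R. Acad. Sci. Paris \textbf{298} (1984), 293--296.
\bibitem{chen-deng-zhang} Z.~Chen, S.~Deng, H.~Zhang, \emph{Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces}, arXiv:2610.21054.
\bibitem{tomdieck} T.~tom Dieck, \emph{Transformation groups}, de Gruyter, 1987.
\bibitem{dittmer} J.~Dittmer, \emph{The Berger conjecture for three dimensional manifolds}, arXiv:2610.41006.
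\bibitem{frauenfelder-labrousse-schlenk} U.~Frauenfelder, C.~Labrousse, F.~Schlenk, \emph{Slow volume growth for Reeb flows on spherizations and contact Bott--Samelson theorems}, J. Topol. Anal. \textbf{7} (2015), 407--451.
\bibitem{frauenfelder-lange-suhr} U.~Frauenfelder, C.~Lange, S.~Suhr, \emph{A Hamiltonian version of a result of Gromoll and Grove}, Ann. Inst. Fourier \textbf{69} (2019), 409--419.
\bibitem{givental} A.~Givental, \emph{Nonlinear generalization of the Maslov index}, Adv. Soviet Math. \textbf{1} (1990), 71--103.
\bibitem{goresky-hingston} M.~Goresky, N.~Hingston, \emph{Loop products and closed geodesics}, Duke Math. J. \textbf{150} (2009), 117--209.
\bibitem{gromoll-grove} D.~Gromoll, K.~Grove, \emph{On metrics on $S^2$ all of whose geodesics are closed}, Invent. Math. \textbf{65} (1981), 175--177.
\bibitem{guillermou-kashiwara-schapira} S.~Guillermou, M.~Kashiwara, P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. \textbf{161} (2012), 201--245.
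\bibitem{kashiwara-schapira} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{kegel-lange} M.~Kegel, C.~Lange, \emph{A Boothby--Wang theorem for Besse contact manifolds}, Arnold Math. J. \textbf{7} (2021), 225--241.
\bibitem{mccleary} J.~McCleary, \emph{A user's guide to spectral sequences}, second edition, Cambridge University Press, 2001.
\bibitem{olsen} J.~Olsen, \emph{Three dimensional manifolds all of whose geodesics are closed}, arXiv:0905.3760.
\bibitem{openai} OpenAI, \emph{Infinitely many closed geodesic images on every Riemannian sphere}, preprint, September 2026, github.com/openai/math.
\bibitem{radeschi-wilking} M.~Radeschi, B.~Wilking, \emph{On the Berger conjecture for manifolds all of whose geodesics are closed}, Invent. Math. \textbf{210} (2017), 911--962.
\bibitem{uebele} P.~Uebele, \emph{Symplectic homology of some Brieskorn manifolds}, Math. Z. \textbf{283} (2016), 243--274.
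\bibitem{wadsley} A.~W.~Wadsley, \emph{Geodesic foliations by circles}, J. Differential Geom. \textbf{10} (1975), 541--549.
\bibitem{ziller} W.~Ziller, \emph{Geometry of the Katok examples}, Ergodic Theory Dynam. Systems \textbf{3} (1983), 135--157.
\end{thebibliography}

\end{document}
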